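\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=0.8in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\tp}{\widetilde\partial}
\newcommand{\na}{\nabla}
\newcommand{\h}{{\rm h}}
\newcommand{\e}{\varepsilon}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1. #2}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
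\numberwithin{equation}{section}

\begin{document}
\title[Blow-up for 3D anisotropic Navier-Stokes equations]
{Finite time blow-up for 3D anisotropic Navier-Stokes equations with smooth force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth solutions of the 3D incompressible Navier-Stokes equations with only horizontal viscosity can blow up in finite time under a smooth, compactly supported force. The fluid starts from rest, the force is horizontal, and the third component of the velocity at the singular point equals $c_0(T_*-t)^{-\frac12-\gamma}$. The same leading profile produces a singularity for every value of the vertical viscosity, with bounds that are uniform as this coefficient tends to zero. The proof is self-contained. It builds on the mechanism found by OpenAI for the isotropic equations.
\end{abstract}
\maketitle

\section{Introduction}

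This paper is devoted to the formation of singularities for the 3D anisotropic Navier-Stokes system
\begin{equation}\label{ANS}
\left\{\begin{aligned}
&\p_tv+v\cdot\na v-\Delta_\h v-\mu\,\p_3^2v+\na p=f,\qquad (t,x)\in\R^+\times\R^3,\\
&\dive v=0,\qquad v|_{t=0}=v_0.
\end{aligned}\right.
\end{equation}
Here $v=(v^\h,v^3)$ is the velocity, $p$ the pressure, $f$ an external force, $\Delta_\h=\p_1^2+\p_2^2$, and $\mu\ge0$ is the ratio of the vertical to the horizontal viscosity.

Eddy viscosities in models of the ocean and the atmosphere have this form, with very small $\mu$ (see \cite{CDGG}). Our main interest is the limiting case $\mu=0$. Its theory is usually set in the following scaling invariant space.

\begin{defi}
{\sl With $\Delta^{\rm v}_\ell$ the homogeneous dyadic blocks in $x_3$, the space $\cB^{0,\frac12}$ is defined by the norm $\|a\|_{\cB^{0,\frac12}}=\sum_{\ell\in\Z}2^{\ell/2}\|\Delta_\ell^{\rm v}a\|_{L^2}$. It embeds in $L^\infty(\R_{x_3};L^2(\R^2))$.}
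\end{defi}

For $\mu=0$ and $f=0$, local well-posedness and global well-posedness for small data were proved by Chemin, Desjardins, Gallagher and Grenier \cite{CDGG} and Iftimie \cite{Iftimie}, and in $\cB^{0,\frac12}$ by Paicu \cite{Paicu}. Larger classes of global solutions were found in \cite{CZ,LPZ}. The large time behavior of small solutions was studied by Ji, Wu and Yang \cite{JWY}, by Xu and Zhang \cite{XZ}, who showed that $v^3$ decays faster than $v^\h$, and by Fujii \cite{Fujii}. These works leave open the basic question, recalled at the beginning of \cite{XZ}, of whether a large smooth solution can break down. We know of no previous example, with or without a smooth force.

For the isotropic equations, the question with a smooth force was answered recently.

\begin{theorem}[OpenAI \cite{OpenAI}; see also \cite{LR1,LR2,LR3}]\label{thmO}
{\sl Let $\mu=1$ and $v_0=0$. There is $f\in C_c^\infty((0,\infty)\times\R^3)$ such that \eqref{ANS} has a smooth solution on $[0,1)$, with fixed compact support and bounded energy, for which $\limsup_{t\to1}\|v(t)\|_{L^\infty}=\infty$.}
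\end{theorem}

This theorem does not transfer to other values of $\mu$. A vertical dilation changes the pressure term, and $\p_3^2v$ is unbounded, so it cannot be moved into the force. Nor does less viscosity automatically help, since viscosity is what extinguishes the oscillations on which the construction relies. Our main result covers the whole family \eqref{ANS}, including the degenerate case.

\begin{theorem}\label{main}
{\sl There exist $c_0,\gamma_0>0$ with the following property. Let $\gamma\in(0,\gamma_0)$, $T_*>0$ and $\mu\ge0$. Then there is $f\in C^\infty_c((0,\infty)\times\R^3)$ with $f^3=0$ such that \eqref{ANS} with $v_0=0$ has a solution $(v,p)\in C^\infty([0,T_*)\times\R^3)$, supported in a fixed ball, which satisfies
\begin{itemize}
\item[(1)] (finite energy) $v\in L^\infty(0,T_*;L^2)$ and $\na_\h v\in L^2(0,T_*;L^2)$;
\item[(2)] (blow-up of the velocity) for $t$ close to $T_*$,
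\begin{equation}\label{rate}
v^3(t,0)=c_0(T_*-t)^{-\frac12-\gamma},\qquad
\|v^\h(t)\|_{L^\infty}\asymp\|v^3(t)\|_{L^\infty}\asymp(T_*-t)^{-\frac12-\gamma};
\end{equation}
\item[(3)] (blow-up of the critical norm) $\|v(t)\|_{\cB^{0,\frac12}}\gtrsim(T_*-t)^{-\gamma}$ for $t$ close to $T_*$.
\end{itemize}
For $0\le\mu\le1$, the supports, the implicit constants and each $C^k$ norm of $f$ are bounded independently of $\mu$.}
\end{theorem}

\begin{rmk}
\begin{itemize}
\item[(1)] The energy estimate for a difference shows that every finite energy strong solution with the same data coincides with $v$ on $[0,T_*)$. Hence, for $\mu=0$, smooth data and forces do not always give a global finite energy solution in Paicu's class.
\item[(2)] The third component is the better behaved one in \cite{XZ}, and its full gradient is controlled by the dissipation. Here it is not forced, and yet it blows up as fast as $v^\h$.
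\item[(3)] We do not remove the force: blow-up for \eqref{ANS} with $\mu=0$ and $f=0$ remains open. For $\mu=1$, the force cannot vanish near the singular point in a construction of the present type \cite{CIV}. An unforced singularity of a different type has been announced for $\mu=1$ by Alp\"oge and Buckmaster (see \cite[Section 1.3]{LR3}).
\end{itemize}
\end{rmk}

In Section \ref{S2} we construct a slender collapsing vortex that solves the leading order equations up to the radial divergence of a stress. In Section \ref{S3} this stress is supplied by short waves, which grow by centrifugal instability \cite{LS} from seeds vanishing to infinite order at the singularity.

This mechanism is due to \cite{OpenAI}, and so are most of its ingredients: the similarity variables, the five moments, the cone condition, the exponential datum on the axis, the distant axial jet, the heat exterior, the radial oscillation of the shear, the pulses with disjoint auxiliary supports, and the cycle of corrections. An exact unforced core, with the resulting formula on the axis, appears in \cite{LR3}. Those papers concern $\mu=1$, and we quote none of their estimates. To reach all $\mu\ge0$, we solve for the core with $\mu$ as a parameter, and we tune the pulses so that horizontal viscosity alone extinguishes them, even where their tangential wave vector is essentially vertical. Two further changes keep the proof short. The middle part of the profile is built at $\gamma=0$, where it is nearly explicit, and a single fast variable is used, in which the oscillating mean corrections are local.

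\smallskip
\noindent{\bf Notations:} $(r,\theta,z)$ are cylindrical coordinates with $z=x_3$, and vector components are taken in the frame $(e_r,e_\theta,e_z)$. We write $a\asymp b$ if $a\lesssim b\lesssim a$, and
\[
\NS_\mu(u,p)=\p_tu+u\cdot\na u-\Delta_\h u-\mu\p_z^2u+\na p,\qquad
\dive_r(T_\theta,T_z)=r^{-2}\p_r(r^2T_\theta)e_\theta+r^{-1}\p_r(rT_z)e_z .
\]
The $\theta$ and $z$ components are called tangential. Symbols introduced in a proof are local to it. From now on the singular time is moved to $t=0$.

\section{The construction of the collapsing vortex}\label{S2}

\subsection{Profiles and their stress}
Let $0\le\gamma<1/100$, $A=\frac12+\gamma$ and $D=\frac12-\gamma$. For $t\le0$ and $(t,z)\ne0$, define $q>0$, $\eta\in[-1,1]$ and $X$ by
\[
-t=q(1-\eta^2),\qquad z=q^D\eta,\qquad X=s/q,\qquad s=r^2/2 .
\]
The function $q$ is smooth and $q\asymp|t|+|z|^{1/D}$. With $d=1-\eta^2$ and $L_\gamma=1-2\gamma\eta^2$, one has for $g=g(X,\eta)$
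\begin{equation}\label{chain}
L_\gamma\p_t(q^\alpha g)=q^{\alpha-1}(-\alpha g+D\eta g_\eta+Xg_X),\qquad
L_\gamma\p_z(q^\alpha g)=q^{\alpha-D}(2\alpha\eta g+dg_\eta-2\eta Xg_X).
\end{equation}

A \emph{profile} consists of functions $F>0$ and $U$ of $(X,\eta)$ and a function $\Pi_0(\eta)$. We put $H=2XF$ and define its five \emph{moments}
\[
M=\int_0^XU,\quad I=\int_0^XH,\quad J=\int_0^XUH,\quad S=\int_0^X\Bigl(U^2-\frac{H^2}{4X}\Bigr),\quad \Pi=\Pi_0+\int_0^XF^2 .
\]
The associated axisymmetric flow is
\begin{equation}\label{flow}
u^0_\theta=r\Omega,\quad \Omega=q^{-1-\gamma}F,\qquad u^0_z=q^{-A}U,\qquad ru^0_r=-\p_z(q^DM),\qquad p^0=q^{-2A}\Pi .
\end{equation}
It is divergence free, and $\p_rp^0=r\Omega^2$. Define $\Phi$ and $\Psi$ by
\[
q^{-\gamma}\Phi=-\int_0^s(\p_t+u^0\cdot\na)(ru^0_\theta)\,ds,\qquad
q^{-A}\Psi=-\int_0^s\bigl((\p_t+u^0\cdot\na)u^0_z+\p_zp^0\bigr)ds .
\]
With $W=2D\eta M+dM_\eta$, the rules \eqref{chain} give
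\begin{equation}\label{diff}
\begin{aligned}
L_\gamma\Phi_X&=(W-X)H_X-(D\eta+dU)H_\eta-\gamma(1-2\eta U)H,\\
L_\gamma\Psi_X&=(W-X)U_X-(D\eta+dU)U_\eta-A(1-2\eta U)U+4A\eta\Pi-d\Pi_\eta+2\eta X\Pi_X .
\end{aligned}
\end{equation}
The integrated forms, which can be checked by differentiation, are
\begin{equation}\label{int}
\begin{aligned}
L_\gamma\Phi&=(1-\gamma)I-D\eta I_\eta+(W-X)H-2(D-\gamma)\eta J-dJ_\eta,\\
L_\gamma\Psi&=D(M-\eta M_\eta)+(W-X)U+4\gamma\eta S-dS_\eta+X(4A\eta\Pi-d\Pi_\eta).
\end{aligned}
\end{equation}
The tangential part of $\NS_0(u^0,p^0)$ is then $-\dive_rT$, where
\begin{equation}\label{stress}
T=\Omega(P-\sigma),\qquad P=\frac{(\Phi,\sqrt{2X}\,\Psi)}{H},\qquad
\sigma=(a,b)=-\frac{(2XF_X,\sqrt{2X}\,U_X)}{F}.
\end{equation}
We call $\sigma$ the shear; note that $\Omega\sigma=-(r\p_r\Omega,\p_ru_z^0)$ and $a=2-2XH_X/H$. By \eqref{int}, $P$ involves only $H$, $U$, the moments and their first $\eta$-derivatives. The \emph{dilation} $(H,U)\mapsto(\sqrt R\,H(X/R,\eta),U(X/R,\eta))$ preserves $\sigma$ and $\Pi_0$, and multiplies $P$ by $R$.

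Let $\cA(P)$ be the set of $\sigma\ne P$ for which $e=(P-\sigma)/|P-\sigma|$ satisfies
\begin{equation}\label{cone}
e\cdot\sigma>0,\qquad (e\times\sigma)^2<2a<|\sigma|^2 .
\end{equation}
In terms of $\varsigma=b/a$ and $\nu=|\sigma|^2/a$, this means $a>0$ and
\begin{equation}\label{cone2}
2<\nu<P_1+\varsigma P_2,\qquad(\nu-2)(P_2-\varsigma P_1)^2<2(P_1+\varsigma P_2-\nu)^2 .
\end{equation}
For fixed $\varsigma$, the solutions $\nu$ form an interval with left endpoint $2$, which is nonempty exactly when $P_1+\varsigma P_2>2$. So $\cA(P)$ is open and connected. If it is nonempty, its closure contains the origin, as one sees by letting $|\varsigma|\to\infty$.

A profile is \emph{admissible} at a point if $\sigma\in\cA(P)$, and \emph{weakly admissible} if $c\sigma\in\cA(P)$ for some $c\ge1$. We use two consequences of \eqref{cone2}.
\begin{itemize}
\item[(F1)] If $a>0$, $\nu\le2$ and $P_1+\varsigma P_2>2$, the profile is weakly admissible.
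\item[(F2)] Put $\rho=P_2/P_1$, and suppose that on a compact set
\begin{equation}\label{inv}
P_1>0,\qquad a>0,\qquad a+b\rho>0,\qquad(a\rho-b)^2<2a(1+\rho^2).
\end{equation}
Then all nearby pairs $(\sigma,P)$ become weakly admissible when $P$ is multiplied by a large enough $R$, and admissible where $a>2$.
\end{itemize}
Indeed, the last inequality in \eqref{inv} is equivalent to $(\nu-2)(\rho-\varsigma)^2<2(1+\varsigma\rho)^2$.

\subsection{The admissible profile}
Given $0<X_a<X_b$ and $c_a,c_b>0$, let
\[
\zeta=\exp\Bigl(-\frac{c_a}{X-X_a}-\frac{c_b}{X_b-X}\Bigr)\ \hbox{ on }(X_a,X_b),\qquad\zeta=0\ \hbox{ elsewhere}.
\]
A function of $(X,\eta)$ is $O_\zeta$ if each of its derivatives is bounded by $C\zeta\operatorname{dist}(X,\{X_a,X_b\})^{-C}$, with $C$ depending on the derivative.

\begin{theorem}\label{profile}
{\sl There are $c_0,\gamma_0>0$ such that for each $\gamma\in(0,\gamma_0)$ there are a smooth profile on $[0,\infty)\times[-1,1]$, numbers $0<X_a<X_*<X_b$ and a weight $\zeta$ with the following properties.
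\begin{itemize}
\item[(1)] $P-\sigma$ is $O_\zeta$ and $|P-\sigma|\gtrsim\zeta$. Its direction $e$ extends continuously to $[X_a,X_b]\times[-1,1]$ and satisfies \eqref{cone} there.
\item[(2)] For each $\mu\ge0$ there is an exact solution of $\NS_\mu(u^c,p^c)=0$ on $\{X\le X_*,\ 2(1+\mu)q^{2\gamma}\le1\}$. It is given by \eqref{flow} with smooth functions $F^c,U^c,\Pi^c$ of $(X,\eta,q^{2\gamma})$, and $U^c=2\eta+c_0$ at $X=0$. When their last argument is zero, these functions form a profile with zero stress, independent of $\mu$, and differ from $F,U,\Pi$ by $O_\zeta$ on $[0,X_*]$.
\item[(3)] Near $X_b$ one has $U=M=0$, and $q^{1-\gamma}\p_zu_\theta^0$ is $O_\zeta$. For $X\ge X_b$, $U=M=0$, and $u_\theta^0$, $p^0$ and $\int_0^rr^2u^0_\theta\,dr$ are restrictions of smooth functions of $(t,r)\in(-\infty,0]\times(0,\infty)$, with $|u_\theta^0|\lesssim r^{-2A}$.
\item[(4)] On some interval $\mathcal I\Subset(X_*,X_b)$, $U=0$, and for each $\eta$ both families $\{1,XF\}$ and $\{X,F,XF\}$ are linearly independent.
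\end{itemize}}
\end{theorem}

The profile is assembled from three pieces, which are constructed in the following subsections.

\begin{lemma}[Middle piece]\label{mid}
{\sl Let $\gamma=0$. There are $\lambda\in(0,\frac18)$ and a profile, smooth for $X>0$, that satisfies \eqref{inv} everywhere and such that
\begin{itemize}
\item[(a)] for small $X$, $U=2\eta$ and $H=c(1-\eta^2/4)X^{3/4}$;
\item[(b)] for large $X$, $U=M=J=0$, $H=c'X^{-\lambda}$, $I=\frac{XH}{1-\lambda}$, $S=\int_X^\infty\frac{H^2}{4X}$ and $\Pi=-\int_X^\infty F^2$;
\item[(c)] $\Pi_0$ is an even polynomial and $\Pi_0''(0)-2\Pi_0(0)>1$.
\end{itemize}}
\end{lemma}

Fix this profile. Fix also $\bar X_0$ such that (a) holds on $(0,\bar X_0]$, and a large $\bar X_1$ such that (b) holds on $[\bar X_1,\infty)$.

\begin{lemma}[Inner piece]\label{inner}
{\sl Given $\delta_0>0$, there are $c_0>0$ and $R>1/\delta_0$ such that for all small $\gamma$ there is a smooth profile on $[0,R\bar X_0]$, with the same $\Pi_0$, as follows. It satisfies {\rm(2)} of Theorem \ref{profile}, it satisfies {\rm(1)} near $X_a$, and it is weakly admissible for $X>X_a$. After the dilation by $R$ is undone, $F$, $U$ and the moments are $\delta_0$-close in $C^2([\bar X_0/2,\bar X_0]\times[-1,1])$ to those of the middle piece.}
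\end{lemma}

\begin{lemma}[Outer piece]\label{outer}
{\sl If $\bar X_1$ is large enough, then for every $R\ge1$ and all small $\gamma>0$ there is a profile on $[R\bar X_1,\infty)$, with $U=0$ and with a choice of the five primitives $M,I,J,S,\Pi$, as follows. With $P$ given by \eqref{int}, it is admissible for $X<X_b$, and it satisfies {\rm(1)} near $X_b$ and {\rm(3)}. As $\gamma\to0$, the profile and its primitives converge in $C^2$ on $[R\bar X_1,3R\bar X_1]$ to those of the dilated middle piece.}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{profile}]
\step1{Interpolation.} Undo the dilation by $R$. With fixed cutoffs, interpolate $F$ and $U$ from the inner to the middle piece on $[\bar X_0/2,\bar X_0]$, and from the middle to the outer piece on $[\bar X_1,2\bar X_1]$. Compute the moments from the axis. For small $\gamma$, the pair $(\sigma,P)$ is $O(\delta_0)$-close on $[\bar X_0/2,2\bar X_1]$ to that of the middle piece. Choose $\delta_0$ small and restore the dilation. By (F2), the profile is weakly admissible on $(X_a,2R\bar X_1]$. It is admissible on $[R\bar X_1,2R\bar X_1]$, where $a$ is close to $2+2\lambda$.

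\step2{Oscillation of the shear.} Work on $[X_a',R\bar X_1]\times[-1,1]$, with $X_a'>X_a$ close to $X_a$. At each point, the numbers $c\ge1$ with $c\sigma\in\cA(P)$ form an interval. A partition of unity therefore gives a smooth choice of $c$, equal to $1$ near both ends. The convex hull of $\cA(P)$ is open, contains $c\sigma$, and has $0$ in its closure, so it contains $\sigma$. Lemma \ref{loops} provides smooth loops $\widetilde\sigma(X,\eta,\vartheta)\in\cA(P)$ with mean $\sigma$, constant near both ends. Let $(\mathsf a,\mathsf b)$ be the $\vartheta$-primitive of $\widetilde\sigma-\sigma$ with mean zero, and put
\[
\log F_N=\log F-\frac{\mathsf a(X,\eta,NX)}{2NX},\qquad U_N=U-\frac{F\,\mathsf b(X,\eta,NX)}{N\sqrt{2X}} .
\]
The new shear is $\widetilde\sigma(X,\eta,NX)+O(1/N)$. The functions $F,U$, the moments and their $\eta$-derivatives change by $O(1/N)$, and hence so does $P$. For large $N$, the profile is admissible on $(X_a,2R\bar X_1]$.

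\step3{Matching the moments.} Undo the dilation again. At $2\bar X_1$, the moments differ from the primitives of the outer piece by $O(\delta_0)$ in $C^2_\eta$, provided $N$ is large. Add two bumps to $U$ and three bumps to $H$ inside $(\bar X_1,2\bar X_1)$. At the power law (b), the linearized changes of the moments are
\[
\int\delta U,\quad\int H\,\delta U,\qquad\int\delta H,\quad-\int\frac{H\,\delta H}{2X},\quad\int\frac{H\,\delta H}{2X^2}.
\]
Distinct powers of $X$ are linearly independent, so the bumps can be chosen to make this map invertible. The implicit function theorem gives smooth coefficients, of size $O(\delta_0)$ in $C^2_\eta$, that match all five moments. By (F2), admissibility is preserved if $\delta_0$ was small enough. Beyond $2R\bar X_1$, the stress is now that of the outer piece. This proves (1)--(3). Finally, (4) holds on $[2R\bar X_1,3R\bar X_1]$, where $F$ is close to a multiple of $X^{-1-\lambda}$.
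\end{proof}

\subsection{Proof of Lemma \ref{mid}}
We take $\Pi=-\int_X^\infty F^2$, and choose the parameters in the order $\delta,K,\varphi,\lambda$. Every function $H$ below is an even quadratic polynomial in $\eta$ with coefficients bounded by $2K$. Hence $X|\Pi|\lesssim K^2$ and $X|\Pi_\eta|\lesssim K^2|\eta|$. Two special cases of \eqref{inv} will be used. If $b=0$, it reduces to $\Phi>0$, $a>0$ and $(a-2)\rho^2<2$. If $a=2$, it reduces to $\Phi>0$ and $b^2-4b\rho<4$.

\step1{The stretching region.} With $y=\log X$, set
\[
H=KH_0(X)\bigl(1-\tfrac14\eta^2\vartheta(y)\bigr),\qquad U=\eta k(y).
\]
Here $H_0$ is a multiple of $X^{3/4}$ near $0$, equals $1$ for $X\ge1$, and satisfies $0\le XH_0'/H_0\le\frac34$. The function $k$ equals $2$ for $y\le0$ and $0$ for $y\ge y_1$, with $-\delta/(1+y)\le k'\le0$ in between. This is possible for large $y_1=y_1(\delta)$. The function $\vartheta$ decreases from $1$ to $0$ on $[y_1,y_1+1]$, with $|\vartheta'|\le2$. Thus $0<a\le2$.

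We have $M=\eta m(X)$ and $W=m\ge0$, with $m=2X$ for $X\le1$. Since $H_X\ge0$, \eqref{diff} gives $\Phi_X\ge\frac K2XH_0'+\frac K4\eta^2(XH_0\vartheta)_X$. Therefore
\[
\Phi>0,\qquad\hbox{and}\qquad\Phi\gtrsim K(1+\eta^2X\vartheta)\quad\hbox{for }X\ge1 .
\]
This proves \eqref{inv} outside $0\le y\le y_1$, since $b=0$ there. On that interval $a=2$ and $|b|\le C_\delta/K$, while \eqref{int} gives $|\Psi|\le CK^2|\eta|(1+y)+C_\delta$. Hence
\[
|b\rho|=\frac{4X|\eta k'\Psi|}{H\Phi}\le C\delta+C_\delta K^{-2}.
\]
We fix $\delta$ small and then $K$ large, so that \eqref{inv} holds.

\step2{Starting the decay.} For $y\ge y_1+1$, keep $U=0$ and let $H$ solve $X^2H_X=-\varphi(\lambda X)H$. Here $\varphi$ is smooth, vanishes near $0$, and satisfies, for a small $\epsilon$,
\[
\varphi(x)=x\ \hbox{ for }x\ge\epsilon,\qquad0\le\varphi\le2\epsilon\ \hbox{ on }[0,\epsilon],\qquad\int_0^\epsilon\frac{\varphi(x)}x\,dx\ge\frac1\epsilon .
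\]
Put $X_1=\lambda^{-10}$. For $X\ge1/\lambda$ we have $H=K_\lambda X^{-\lambda}$, and $H=K(1+o(1))$ up to $3X_1$ as $\lambda\to0$. For $X\le X_1$, \eqref{int} gives $|\Psi|\le C_1$ with $C_1$ independent of $\epsilon$ and $\lambda$. For small $\lambda$, \eqref{diff} gives
\[
\Phi\ge cK+\frac K4\int_0^{\lambda X}\frac{\varphi(x)}x\,dx .
\]
The condition $(a-2)\rho^2<2$ reads $2\varphi(\lambda X)\Psi^2<\Phi^2$. It holds for small $\epsilon$, both when $\lambda X\le\epsilon$ and when $\lambda X\ge\epsilon$.

\step3{Removing three moments.} At $X_1$, the quantities $M$, $J$ and $I-XH/(1-\lambda)$ are polynomials in $\eta$. The first two are $O(1)$ and the third is $O(1/\lambda)$. We cancel $M$ and $J$ by adding to $U$ two bumps $X_1^{-1}\phi_i(X/X_1)$ supported in $(X_1,2X_1)$. The corresponding matrix has determinant comparable to $\lambda$, so the coefficients are $O(1/\lambda)$. We cancel the third quantity by adding one such bump to $H$ in $(2X_1,3X_1)$. For all $X\ge X_1$, \eqref{int} now gives
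\begin{equation}\label{far}
\Phi=\frac\lambda{1-\lambda}K_\lambda X^{1-\lambda}+O(1/\lambda),\qquad\Psi=O(1/\lambda).
\end{equation}
Hence $\rho$, $b$ and $a-2$ are uniformly $o(1)$ there, and \eqref{inv} holds.

\step4{The axial jet.} It remains to achieve $S(\infty)=0$. Let $\xi=\lambda\log X$, and denote $d/d\xi$ by a dot. Since $\int_0^\infty\xi^2e^{-2\xi}d\xi=\frac14$, there is $\beta\in C_c^\infty(0,\infty)$ with $\beta\ge0$, $\dot\beta\le1$ and $\int\beta^2e^{-2\xi}d\xi>\frac16$. Put
\[
g_0=\beta e^{-\xi},\qquad g=(1-2\lambda)g_0+2\lambda\dot g_0,
\]
and add $c(\eta)K_\lambda\sqrt{2X}\,g(\xi)$ to $M$. The added velocity $U=cK_\lambda(g+2\lambda\dot g)/\sqrt{2X}$ is supported where $X\ge e^{c_1/\lambda}$, for some $c_1>0$. The final value of $M$ is unchanged. So is that of $J$, because the change in $-\int MH_X\,dX$ is a multiple of $\int\p_y(e^{y/2-\xi}g_0)\,dy=0$.

Let $\mathcal E(\eta)$ be the value of $-S(\infty)$ before the jet is added. By Steps 1--3,
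\[
\mathcal E=\frac{K^2}{8\lambda}(1+o(1)),\qquad\mathcal E'=O(1),\qquad\eta\mathcal E'\le o(1).
\]
The jet adds $c^2\frac{K^2}{2\lambda}\bigl(\int g_0^2\,d\xi+o(1)\bigr)$ to $S(\infty)$. So $S(\infty)=0$ determines a smooth $c>0$, with $c^2<\frac32$, $c'=O(\lambda)$ and $\eta c'\le o(\lambda)$. On the support of the jet, \eqref{int} gives
\[
\Phi=\lambda XH(1+o(1)),\qquad\Psi=-K_\lambda\sqrt{2X}\bigl(c\lambda\dot g+\tfrac12\eta c'g\bigr)+O(1/\lambda).
\]
Consequently $a=2+2\lambda$, $b=c\beta+o(1)$ and $\rho=2c(\beta-\dot\beta)-\lambda^{-1}\eta c'\beta+o(1)$. In particular $\rho$ is bounded, and
\[
b^2-4b\rho\le c^2(8\beta-7\beta^2)+o(1)\le\tfrac32\cdot\tfrac{16}7+o(1)<4 .
\]
So \eqref{inv} holds for small $\lambda$. Outside the jet, \eqref{far} remains valid. This proves (a) and (b). Finally, $\Pi_0=-\int_0^\infty F^2$ is an even polynomial with $-\Pi_0(0)\gtrsim K^2$ and $\Pi_0''(0)\ge-o(1)$, which gives (c). \qed

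\subsection{Proof of Lemma \ref{inner}}
The parameters are chosen in the order $c_0,\epsilon,\Lambda,\iota,\gamma,\delta$.

\step1{The exact core.} Put $U_0=2\eta+c_0$ and
\[
\omega=\frac\eta2+dU_0,\qquad B=\omega U_0'+\Bigl(\frac12-\eta U_0\Bigr)U_0-2\eta\Pi_0+d\Pi_0' .
\]
For small $c_0>0$, $\omega$ has exactly one zero $\eta_*=-\frac25c_0+O(c_0^2)$ in $[-1,1]$. By Lemma \ref{mid}(c),
\[
B(\eta_*)=\bigl(\Pi_0''(0)-2\Pi_0(0)-\tfrac14\bigr)\eta_*+O(c_0^3)\ne0 .
\]
Choose $\epsilon>0$ so that $\chi=\omega^2/(\omega^2+\epsilon^2)$ has the property that $B\neq0$ on $\{\chi\le\frac9{10}\}$. Let $\phi'=-\omega/(\omega^2+\epsilon^2)$.

Apply Lemma \ref{CK} in a complex neighborhood of the curve $\{q=1\}$, with the axis data
\[
\Omega=\iota\,q^{-1-\gamma}e^{\Lambda\phi(\eta)},\qquad u=q^{-A}U_0,\qquad p=q^{-2A}\Pi_0 .
\]
For $|\iota|\le\iota_0(\Lambda)$ these are bounded independently of $\Lambda$. We obtain functions $F^c,U^c,\Pi^c$ of $(X,\eta,\mathsf e)$ for $X\le X_*$, with $X_*$ independent of $\Lambda,\iota,\gamma,\mu$. The scaling $(t,s,z)\mapsto(\lambda't,\lambda's,\lambda'^Dz)$, with amplitudes as in \eqref{flow}, preserves the data and multiplies the parameter $\mathsf e$ of \eqref{core} by $\lambda'^{2\gamma}$. So substituting $\mathsf e=q^{2\gamma}$ gives an exact solution of $\NS_\mu=0$. For $\mathsf e=0$, \eqref{core} says that the profile has zero stress, that is, $P^c=\sigma^c$. From now on $\mathsf e=0$.

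Let first $\gamma=0$ and $\iota\to0$. Then $\Pi^c\to\Pi_0$, $U^c$ tends to a limit independent of $\Lambda$, and $F^c/\iota$ tends to a limit $\widetilde F$. By Lemma \ref{CK}(2), as $\Lambda\to\infty$,
\begin{equation}\label{bessel}
e^{-\Lambda\phi}\widetilde F(Y/\Lambda,\eta)\to\mathcal J(\chi Y)\quad\hbox{in }C^\infty([0,5]\times[-1,1]),\qquad\mathcal J(Z)=\sum_{k\ge0}\frac{(-Z/2)^k}{k!\,(k+1)!}.
\end{equation}
The alternating series show that $\mathcal J>0$ on $[0,4]$ and $(Z\mathcal J)'<0$ on $[3.6,4]$. Set $X_a=4/\Lambda$. On $[0,X_a]$ we thus have
\[
a=O(\chi)+o(1),\qquad\p_\eta\log\widetilde F=\Lambda\phi'+O(1),\qquad U^c=U_0+O(1/\Lambda),
\]
the last with all $\eta$-derivatives. Moreover $a(X_a,\eta)>2$ where $\chi\ge\frac9{10}$.

\step2{A frozen continuation.} Let $(F^*,U^*)=(F^c,U^c)$ for $X\le X_a$. For $X\ge X_a$, put $U^*=U^c(X_a,\eta)$ and
\[
\log\frac{F^*}\iota=\vartheta(X)\log\frac{F^c(X_a,\eta)}\iota+(1-\vartheta(X))\log\Bigl(1-\frac{\eta^2}4\Bigr)-\int_0^X\frac{a_0}{2X}\,dX .
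\]
Here $a_0$ is nondecreasing, vanishes exactly for $X\le20$, and equals $\frac12$ for $X\ge21$. The cutoff $\vartheta$ equals $1$ for $X\le21$, and decreases to $0$ so slowly in $\log X$ that $|a^*-a_0|\le\frac14$. For large $X$, $H^*$ is the dilation of the function in Lemma \ref{mid}(a) by a factor $R=C_\Lambda\iota^{-4}$.

Put $\Theta=\Phi^*_X/H^*$. At $\gamma=0$, \eqref{diff} gives
\[
\Theta=\Bigl(\frac WX-1\Bigr)\Bigl(1-\frac a2\Bigr)-\Bigl(\frac\eta2+dU^*\Bigr)\p_\eta\log F^*,\qquad X\p_XP_1^*=X\Theta-\Bigl(1-\frac a2\Bigr)P_1^* .
\]
In the limit $\iota\to0$, we have $W/X=2+c_0\eta+O(1/\Lambda)$ and $|\phi'|+|\omega|\lesssim\sqrt\chi$. So, as $\Lambda\to\infty$,
\[
\Theta=(1+c_0\eta+o(1))\Bigl(1-\frac a2\Bigr)+\vartheta\bigl(\Lambda\chi+O(\sqrt\chi)+o(1)\bigr)+(1-\vartheta)(\omega+o(1))\frac{2\eta}{4-\eta^2}.
\]
Since $\eta\omega\ge-c_0$, for large $\Lambda$ and then small $\iota>0$ we get
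\[
\Theta\ge\tfrac9{10}\Lambda\chi+\tfrac12\quad\hbox{for }X\le20,\qquad\Theta\ge\tfrac14\quad\hbox{for }X\ge20 .
\]
We claim that
\begin{equation}\label{frozen}
a^c>0\hbox{ and }\nu^c>2\hbox{ at }X_a;\qquad P_1^*>2\hbox{ or }P_2^*\ne0\hbox{ on }[X_a,20];\qquad P_1^*>2\hbox{ for }X\ge10 .
\end{equation}
Indeed, $a^c=P_1^*>0$ at $X_a$ because $\Theta>0$. On $[X_a,20]$ we have $\p_X(XP_1^*)=X\Theta\ge X/2$, so $P_1^*>2$ on $[10,20]$. This persists for $X\ge20$, where $X\Theta\ge5$. If $\chi\ge\frac9{10}$, then $P_1^*=a^c>2$ at $X_a$, and this persists because $X\Theta>3$. If $\chi\le\frac9{10}$, then \eqref{diff} gives $\Psi^*_X=-B+O(1/\Lambda)$ on $(0,20]$ in the limit $\iota\to0$. Hence $P_2^*\ne0$ there, and $|b^c|=|P_2^*|\to\infty$ at $X_a$ while $a^c$ stays bounded. This proves \eqref{frozen}.

Take $c_0$ small, $\Lambda$ large and $\iota$ small. Then $R>1/\delta_0$, and the closeness required in the lemma holds for $(F^*,U^*)$ with $\delta_0/2$. Here we use that the contribution of a fixed bounded $X$-interval to the undilated moments tends to zero as $R\to\infty$. This closeness, and \eqref{frozen} on $X\le R\bar X_0$, persist for small $\gamma$.

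\step3{Smoothing the corner.} By \eqref{frozen} and a partition of unity, there is a smooth $\varsigma(X,\eta)$ on $X\ge X_a$ such that $P_1^*+\varsigma P_2^*>2$, with $\varsigma=b^c/a^c$ near $X_a$ and $\varsigma=0$ for $X\ge15$. Let $\kappa=\kappa_0((X-X_a)/\delta)$, where $\kappa_0$ is smooth and nondecreasing, equals $e^{-1/x}$ for small $x>0$, and equals $1$ for $x\ge1$. Let $\psi(X)$ be a cutoff equal to $1$ for $X\le21$ and to $0$ for $X\ge22$. We keep the core for $X\le X_a$, and define $(F,U)$ for $X\ge X_a$ by prescribing the shear
\[
\sigma=(1-\kappa)\sigma^c+\delta\kappa\psi\,(1,\varsigma)+\sigma^* .
\]
This profile is smooth. It differs from $(F^*,U^*)$ by $O(\delta)$ with all $\eta$-derivatives, and with all derivatives for $X\ge22$. Thus $P\to P^*$ uniformly as $\delta\to0$, and (F1) gives weak admissibility for $X\ge X_a+\delta$.

On $[X_a,X_a+\delta]$ we have $\sigma=(1-\kappa')\sigma^c$, where $\kappa'=(1-\delta/a^c)\kappa$. Since $\kappa$ is monotone, $F-F^c$, $U-U^c$ and their $\eta$-derivatives are $O((X-X_a)\kappa)$. Hence $P=\sigma^c+O((X-X_a)\kappa)$. Fix $\kappa_1>0$, independent of $\delta$, with $(1-\kappa_1)\nu^c>2$ near $X_a$, and put $\kappa''=\min(\kappa',\kappa_1)$. Then
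\[
P-(1-\kappa'')\sigma^c=\kappa''\bigl(\sigma^c+O(X-X_a)\bigr),
\]
so that $(1-\kappa'')\sigma^c\in\cA(P)$ for small $\delta$. This proves weak admissibility. Near $X_a$ we have $\kappa''=\kappa'$. There the profile is admissible, $e\to\sigma^c/|\sigma^c|$, and $|P-\sigma|\asymp e^{-\delta/(X-X_a)}$. The $O_\zeta$ bounds, with $c_a=\delta$, follow by differentiating the definition of the profile. \qed

\subsection{Proof of Lemma \ref{outer}}
Write the dilated power law as $H=c_*X^{-\lambda}$, and let
\[
G(X,\eta)=\frac1{\Gamma(1+\gamma)}\int_0^\infty e^{-w}w^\gamma(X+2dw)^{-\gamma}dw=X^{-\gamma}\bigl(1+O(\gamma/X)\bigr).
\]
The error bound persists under $X\p_X$ and $\p_\eta$. Since $q(X+2dw)=s-2tw$, the function $q^{-\gamma}G$ depends only on $(t,s)$, and it is smooth for $t\le0<s$. An integration by parts in $w$ shows that it solves $\p_t=2s\p_s^2$, which is the heat equation for $ru_\theta$.

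Put $X_2=\gamma^{-1/\lambda}$ and $H=Gg(X)$, where $g=c_*X^{\gamma-\lambda}$ for $X\le X_2$ and
\[
g'=-(\lambda-\gamma)c_*X^{\gamma-\lambda-1}\psi_1(X/X_2)+c''X_b^{-1}\psi_2(X/X_b).
\]
Here $\psi_1$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ beyond $2$. The bump $\psi_2$ is supported in $[\frac12,1]$, is positive inside, and equals $e^{-1/(1-x)}$ near $1$. Let $Q(X)=-\int_0^XX^{1-\gamma}g'$, and choose $c''>0$ so that $Q(X_b)=0$. Then $c''\to0$ as $X_b\to\infty$.

For large $X_b$ we have $-\lambda\le Xg'/g\le\gamma/4$, and hence $2+\gamma\le a\le3$. With constants depending only on $\lambda$, we also have $g\asymp c_*\min(X,X_2)^{\gamma-\lambda}$, $Q\asymp c_*\min(X,X_2)^{1-\lambda}$ for $X\le X_b/2$, and
\begin{equation}\label{Q}
X^{1-\gamma}(g')_-+\int_X^\infty X^{-\gamma}|g'|\lesssim Q/X\qquad\hbox{for }X<X_b .
\end{equation}
We choose the primitives $M=J=0$ and
\[
S=\int_X^\infty\frac{H^2}{4X},\qquad\Pi=-\int_X^\infty F^2,\qquad I=\frac{X^{1-\gamma}g+Q}{1-\gamma}-\int_X^\infty(G-X^{-\gamma})g .
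\]
For $X\le X_2$, the first term of $I$ equals $c_*X^{1-\lambda}/(1-\lambda)$. Since $X_2^{-\lambda}=\gamma$, the last term of $I$ and the contribution of $X\ge X_2$ to $S$ and $\Pi$ are $O(c_*\gamma+c_*^2\gamma)$. This gives the convergence as $\gamma\to0$.

For $X\ge X_b$, the functions $q^{1-\gamma}I$, $q^{-2\gamma}S$ and $p^0$ are independent of $z$. So there $\Psi=0$, and the heat equation gives $\Phi=-q^\gamma\p_t(q^{1-\gamma}I)=2H-2XH_X=aH$. Thus $P=\sigma$ for $X\ge X_b$. Integrating \eqref{diff} inward from $X_b$, we obtain
\[
\Phi-aH=2XGg'+\int_X^\infty\Bigl(\frac{XG}{L_\gamma}+2G-2XG_X\Bigr)g',\qquad
\Psi=\frac\eta{L_\gamma}\int_X^\infty\Bigl(1-\frac X{X'}\Bigr)(G^2gg')(X')\,dX' .
\]
By \eqref{Q}, if $\bar X_1$ is large, then
\[
\Phi-aH\ge2XG(g')_++Q/2,\qquad\sqrt{2X}\,|\Psi|\lesssim c'\bar X_1^{-\frac12-\lambda}Q .
\]
So $e_1>0$ and $|e_2|\le\frac12$. As $b=0$ and $2<a\le3$, this implies \eqref{cone}. Near $X_b$, $g'$ is a multiple of $e^{-X_b/(X_b-X)}$ and $Q=o(g')$, so $e\to(1,0)$. The displayed formulas give the bounds in (1) with $c_b=X_b$. Property (3) follows from $ru^0_\theta=(q^{-\gamma}G)g$. \qed

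\section{Finite time blow-up of the solution to \eqref{ANS}}\label{S3}

We fix $\gamma$, the profile of Theorem \ref{profile}, and $\mu\ge0$. Put $\e=q^\gamma$ and $\kappa=\frac1{10}$. The \emph{annulus} is the set $\{X_a<X<X_b,\ q<q_*\}$, where $q_*$ is small and is fixed once, in Subsection \ref{Spulse}. All estimates below are uniform for $\mu$ in a bounded set.

\subsection{Units, cells and phases}
We measure lengths in the unit $q^{1/2}$ and times in the unit $q^{1+\gamma}$. So velocities are measured in $q^{-A}$, pressures and stresses in $q^{-2A}$, and so on. \emph{Every estimate below refers to the quantity divided by its unit.} In the annulus, $r$, $u_\theta^0$ and $u_z^0$ then have size at most one, while $u^0_r$, $T$ and the viscosity have size at most $\e$.

We let all fields depend on an additional time variable $\tau\in\R$. Physical fields are recovered at the end by setting
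\begin{equation}\label{tau}
\tau=t+r^{2+2\gamma(1-\kappa)} .
\end{equation}
Accordingly, in $\na$, $\curl$ and $\NS_\mu$ we replace $\p_t$ and $\p_r$ by the commuting operators
\[
\tp_t=\p_t+\p_\tau,\qquad\tp_r=\p_r+\varrho\,\p_\tau,\qquad\varrho=\p_r\bigl(r^{2+2\gamma(1-\kappa)}\bigr).
\]
Define $q_j$ by $q_j^{1+\gamma}=2^{-j}j^{-2}$, so that $q_j\asymp q_{j+1}$ and $j\asymp|\log q_j|$. All functions of $\tau$ will be $2^{-j}$-periodic when $q_{j+1}\le q\le q_j$. This period is about $j^2$ time units. We write $\av g$ for the average over $\tau$ and $\overline g$ for the average over $\theta$.

Let $\ell=|\log q|+\operatorname{dist}(X,\{X_a,X_b\})^{-1}$. A function $g(t,r,z,\tau)$ on the annulus has \emph{order $\alpha$ with weight} $\mathsf w$ if
\[
|\mathcal Dg|\le C\e^\alpha\ell^C\mathsf w
\]
for every product $\mathcal D$ of the operators $q^{1/2}\p_r$, $q^D\p_z$, $q\p_t$ and $q^{1+\gamma}\p_\tau$, with $C$ depending on $\mathcal D$ and $g$. The operators $\p_r$ and $\p_\tau$ preserve the order. The operators $\p_t$ and $\p_z$, and multiplication by the viscosity, raise it by one. Multiplication by $\varrho^{\pm1}$ changes it by $\mp\kappa$.

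Let $\cM^\alpha$ be the class of functions of order $\alpha$ with weight $\zeta$, extended by zero outside the annulus. Let $\cS^\alpha$ be the class of functions of $(t,z)$ of order $\alpha$ with weight $1$, with $\ell$ replaced by $|\log q|$. If $g\in\cM^\alpha$ is independent of $\tau$, then $\int_0^\infty r^ig\,dr\in\cS^\alpha$. If this integral vanishes, then
\begin{equation}\label{prim}
\int_0^rr^ig\,dr\in\cM^\alpha .
\end{equation}
To see this, integrate from the nearer edge, where $\zeta\operatorname{dist}(X,\{X_a,X_b\})^{-C}$ is monotone.

\smallskip\noindent{\bf Cells.} Take a partition of unity $\sum_c\chi_c^2=1$ on the closed annulus, in the variables $(\log q,X,\eta)$. The support of $\chi_c$, called a cell, has an index $j$, lies in $\{q_{j+1}<q<q_{j-1}\}$, and has diameter $O(j^{-4})$. The derivatives of $\chi_c$ are bounded by powers of $j$, and each cell meets at most $N_0$ others.

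Each cell carries two \emph{labels} $\mathfrak c=(c,\pm)$. Choose $2N_0+2$ disjoint closed intervals of equal length $c_1$ in $(\frac14,\frac12)$. Assign one of them, $I_{\mathfrak c}$, to each label, so that distinct labels whose cells meet receive distinct intervals. A label is \emph{active} when $2^j\tau\in I_{\mathfrak c}+\Z$. Doubling maps $(\frac14,\frac12)$ to $(\frac12,1)$, so \emph{two distinct labels are never active at the same point}, even if their indices differ.

On a cell we form the units with the constant $q_j$, and we put $\e_j=q_j^\gamma$. During an active interval, let $\xi\in[0,L]$ be the part of $\tau$ elapsed since its beginning. Here $L=c_1j^2$.

\smallskip\noindent{\bf Phases.} Choose a point of the cell in the closed annulus, with radius $r_c$. Using the values of $\Omega$ and $\sigma$ at this point, and identifying $\R^2$ with the span of $e_\theta,e_z$, put
\[
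N=\frac\sigma{|\sigma|},\qquad K=N^\perp,\qquad c_*^2=\frac{|\sigma|^2-2a}{2a},\qquad\lambda(s)=\frac{2a\Omega c_*}{|\sigma|\sqrt{1+s^2}} .
\]
In this section $s$ denotes a real parameter. The condition \eqref{cone} says that $c_*>0$ and $c_*|e\cdot K|<e\cdot N$. By compactness there is $s_*>0$ such that
\begin{equation}\label{margin}
c_*\sqrt{1+s_*^2}\,|e\cdot K|<s_*\,e\cdot N
\end{equation}
at every point of the closed annulus. For the label $(c,\pm)$, let $s(\xi)=\pm s_*(\frac12+\xi/L)$. Define $k\asymp\e_j^{-1/2}$, a growth rate $g$ and an envelope $G$ by
\[
g(\xi)=\lambda(s(\xi))-\e_jk^2\bigl(s(\xi)^2+K_\theta^2+\mu K_z^2\bigr),\qquad g(L/2)=0,\qquad G(\xi)=\exp\int_{L/2}^\xi g .
\]
When $\mu=0$ and $b=0$, the term $K_\theta^2+\mu K_z^2$ vanishes, so all the damping comes from the radial tilt $s$. This suffices: since $|s|\ge s_*/2$, we have $-g'\asymp1/L$ in every case, and therefore
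\begin{equation}\label{gauss}
e^{-C(\xi-L/2)^2/L}\le G(\xi)\le e^{-c(\xi-L/2)^2/L}.
\end{equation}
Choose constants $n_1,n_2$ with $kn_1\in\Z\setminus\{0\}$ and
\[
(n_1/r_c,n_2)=K+\frac{s'}{\Omega|\sigma|}N+O(1/k),\qquad s'=\pm s_*/L .
\]
With the variable coefficient $\omega=n_1u^0_\theta/r+n_2u^0_z$, define
\[
\varphi_{\mathfrak c}=k\Bigl(n_1\theta+n_2z+s(0)r-\xi\omega+\int_{r_c}^r\varrho\,\omega\,dr\Bigr),\qquad n=k^{-1}\na\varphi_{\mathfrak c}.
\]
The integral cancels the term $-\varrho\omega$ produced by $\tp_r\xi=\varrho$, so $n_r=s(0)-\xi\p_r\omega$. On the cell, $\p_r\omega=-s'+O(j^{-4})$. Moreover $n_z-n_2$ and $k^{-1}\tp_t\varphi_{\mathfrak c}+\omega$ have order $1-\kappa$. Hence $n$ has order $0$, and
\begin{equation}\label{phase}
n=s(\xi)e_r+K+O(1/L),\qquad\p_\xi n=O(1/L),\qquad(\tp_t+u^0\cdot\na)\varphi_{\mathfrak c}\hbox{ has order }\tfrac12-\kappa .
\end{equation}

\smallskip\noindent{\bf Waves and mean flows.} Let $\cW^\alpha$ be the class of real sums
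\[
\sum_{\mathfrak c}\sum_{0<|l|\le l_0}\widehat w_{\mathfrak c,l}(t,r,z,\tau)\,e^{il\varphi_{\mathfrak c}},
\]
where $l_0$ is finite and the amplitudes are smooth, are supported in the cell and inside the active intervals, and have order $\alpha$ with weight $\sqrt\zeta\,G$, uniformly in $\mathfrak c$. Let $\cN$ be the class of such sums whose amplitudes have every order with weight $\sqrt\zeta$. Elements of both classes have zero angular mean.

A \emph{pulse of order $\alpha$} is a pair $(w,\pi)$ where $w\in\cW^\alpha$ is the curl of an element of $\cW^{\alpha+\frac12}$, and $\pi\in\cW^{\alpha+\frac12}$. A \emph{mean flow of order $\alpha$} is a field
\[
m=m_\theta e_\theta+\curl(r^{-1}\psi e_\theta)\qquad\hbox{with}\qquad m_\theta,\ \psi,\ m_z=r^{-1}\tp_r\psi\in\cM^\alpha,\qquad\int_0^\infty r^2\av{m_\theta}\,dr=0 .
\]
It satisfies $m_r=-r^{-1}\p_z\psi\in\cM^{\alpha+1}$ and $\int_0^\infty r\av{m_z}\,dr=0$.

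If $w,m$ have order $\alpha$ and $w',m'$ have order $\alpha'$, then with $\alpha''=\alpha+\alpha'$,
\begin{equation}\label{alg}
\begin{gathered}
w\otimes w'\in\cW^{\alpha''}+\cM^{\alpha''},\qquad w\cdot\na w'\in\cW^{\alpha''-\kappa}+\cM^{\alpha''-\kappa},\\
m\cdot\na w',\ w\cdot\na m'\in\cW^{\alpha''-\frac12},\qquad m\cdot\na m'\in\cM^{\alpha''}.
\end{gathered}
\end{equation}
Indeed, distinct labels do not interact, and $G\le1$. A derivative of a phase costs $\frac12$, and a derivative of an amplitude costs at most $\kappa$. For $w\cdot\na w'$, note that $\dive w=0$ forces $kn\cdot\widehat w$ to have order $\alpha-\kappa$. For $m\cdot\na m'$, note that $\tp_r$ is always multiplied by $m_r$.

\subsection{The estimate of the background flow}

\begin{lemma}\label{back}
{\sl There is a divergence free axisymmetric flow $(u_B,p_B)$, independent of $\tau$, which equals $(u^c,p^c)$ for $X\le X_a$ and $(u^0,p^0)$ for $X\ge X_*$. It differs from $(u^0,p^0)$ by $O(\e^2)$ with all normalized derivatives, and
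\[
\int_0^\infty r^2(u_{B,\theta}-u^0_\theta)\,dr=\int_0^\infty r(u_{B,z}-u_z^0)\,dr=0,\qquad\NS_\mu(u_B,p_B)+\dive_rT\in\cM^2 .
\]}
\end{lemma}

\begin{proof}
Let $(u^{c,0},p^{c,0})$ be the flow of the core profile with last argument zero. It differs from $(u^c,p^c)$ by $O(\e^2)$. Multiply the differences of the swirls, stream functions and pressures by a cutoff in $X$ that equals $1$ near $[0,X_a]$ and is supported in $[0,X_*)$. Add the results to those of $(u^0,p^0)$. Then add to the swirl a bump supported in $(X_a,X_*)$, with coefficient in $\cS^2$, to restore the first integral.

The radial component of $\NS_0(u^0,p^0)$ contains only terms with $u_r^0$, and it has order $2$. The term $\mu\p_z^2u^0$ has order $3$. So the residual has the stated order, and it remains to check the weight. Near $X_b$, the only error is $-\mu\p_z^2u^0$, which has weight $\zeta$ by Theorem \ref{profile}(3). Near $X_a$, we have $u_B=u^c+(u^0-u^{c,0})$, and the bracket has weight $\zeta$. Hence
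\[
\NS_\mu(u_B,p_B)-\NS_\mu(u^c,p^c)=\NS_\mu(u^0,p^0)-\NS_\mu(u^{c,0},p^{c,0})+\cM^2=-\dive_rT+\cM^2,
\]
because the core profile has zero stress.
\end{proof}

We denote by $\cL(w,\pi)$ the linearization of $\NS_\mu$ at $(u_B,p_B)$.

\subsection{The construction of the pulses}\label{Spulse}
Put $\cC(w,w')=\av{\overline{w_r\,(w'_\theta,w'_z)}}$.

\begin{lemma}\label{pulse}
{\sl If $q_*$ is small enough, the following statements hold for every $\alpha$.
\begin{itemize}
\item[(1)] For every $f\in\cW^\alpha$ there is a pulse of order $\alpha$ with $\cL(w,\pi)-f\in\cW^{\alpha+\frac12-\kappa}+\cN$.
\item[(2)] There is a pulse $(w_0,\pi_0)$ of order $\frac12$ with $\cL(w_0,\pi_0)\in\cW^{1-\kappa}+\cN$ and $\cC(w_0,w_0)-T\in\cM^{\frac32-\kappa}$.
\item[(3)] For every pair $\Sigma\in\cM^\alpha$ independent of $\tau$, there is a pulse of order $\alpha-\frac12$ with $\cL(w,\pi)\in\cW^{\alpha-\kappa}+\cN$ and $\cC(w_0,w)+\cC(w,w_0)-\Sigma\in\cM^{\alpha+\frac12-\kappa}$.
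\end{itemize}}
\end{lemma}

\begin{proof}
\step1{The amplitude equation.} Let $\mathsf Bw=-2\Omega w_\theta e_r+\Omega w_r(2e_\theta-\sigma)$, with variable $\Omega$ and $\sigma$, and let $|n|_\mu^2=n_r^2+n_\theta^2+\mu n_z^2$. For amplitudes $\widehat w,\widehat\pi$ of order $\alpha$,
\begin{equation}\label{symbol}
\cL\Bigl(\widehat we^{il\varphi},\frac{\widehat\pi e^{il\varphi}}{ikl}\Bigr)
=\bigl(\p_\xi\widehat w+\mathsf B\widehat w+l^2\e_jk^2|n|_\mu^2\widehat w+\widehat\pi n\bigr)e^{il\varphi}+\cW^{\alpha+\frac12-\kappa}.
\end{equation}
The remainder consists of the following terms. The transport of the phase gains $\frac12-\kappa$ by \eqref{phase}. So do the derivatives of the pressure amplitude, and the viscous terms with one factor $k$. The other viscous terms gain $1-2\kappa$. The terms containing $\p_t$, $\p_z$, $u^0_r$ or $u_B-u^0$ applied to amplitudes or coefficients gain at least $1-\kappa$.

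On each active interval, and for each fixed $(t,r,z)$, we solve
\begin{equation}\label{ode}
\p_\xi\widehat w+\mathsf B\widehat w+l^2\e_jk^2|n|^2_\mu\widehat w+\widehat\pi n=\widehat f,\qquad n\cdot\widehat w=0 .
\end{equation}
The constraint determines $\widehat\pi=|n|^{-2}\bigl(n\cdot(\widehat f-\mathsf B\widehat w)+\p_\xi n\cdot\widehat w\bigr)$.

Suppose first that the coefficients are frozen and $n=se_r+K$. The projection of $-\mathsf B$ on $n^\perp$ has, in the basis $(e_r-sK,N)$, the matrix
\[
\frac\Omega{|\sigma|}\begin{pmatrix}0&2a/(1+s^2)\\|\sigma|^2-2a&0\end{pmatrix}.
\]
Its eigenvalues are $\pm\lambda(s)$, with eigenvectors $e_r-sK\pm c_*\sqrt{1+s^2}\,N$. Let $E_\pm(\xi)$ be the orthogonal projections of these vectors on the actual plane $n^\perp$, and write $\widehat w=y_+E_++y_-E_-$. By \eqref{phase}, the homogeneous equation becomes
\begin{equation}\label{diag}
\p_\xi y=\bigl(\operatorname{diag}(\lambda,-\lambda)-l^2\e_jk^2|n|_\mu^2+O(1/L)\bigr)y .
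\end{equation}
We have $l^2|n|_\mu^2\ge s^2+K_\theta^2+\mu K_z^2-O(1/L)$, and the interval has length $L$. So the propagator from $\xi'$ to $\xi\ge\xi'$ is bounded by $CG(\xi)/G(\xi')$.

\step2{Proof of (1).} For each amplitude $\widehat f$ of $f$, solve \eqref{ode} with $\widehat w=0$ at $\xi=0$. Duhamel's formula bounds $\widehat w$ by $\e^\alpha\ell^C\sqrt\zeta\,G$. A derivative in $(t,r,z)$ solves the same linear system, with a source made of lower derivatives and of coefficients bounded by powers of $j$. Derivatives in $\xi$ are given by the equation. By induction, $\widehat w$ and $\widehat\pi$ have order $\alpha$ with weight $\sqrt\zeta\,G$. They are supported in the cell and inherit the periodicity of $\widehat f$.

Let $\psi=\psi_0(\xi/L)$, where $\psi_0\in C_c^\infty(0,1)$ equals $1$ on $[\frac14,\frac34]$. Take the sums over $\mathfrak c$ and $l$ of
\begin{equation}\label{curl}
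w=\curl\Bigl(\frac{i\,n\times\psi\widehat w}{kl|n|^2}e^{il\varphi}\Bigr)=\psi\widehat we^{il\varphi}+\cW^{\alpha+\frac12-\kappa},\qquad\pi=\frac{\psi\widehat\pi}{ikl}e^{il\varphi}.
\end{equation}
The cutoff produces the errors $(\psi-1)\widehat f$ and $\p_\xi\psi\,\widehat w$. By \eqref{gauss}, $G\le e^{-cj^2}$ on their support, so they belong to $\cN$. Now \eqref{symbol} gives (1).

\step3{Proof of (2) and (3).} Let $\widehat w_{\mathfrak c}$ be the real solution of \eqref{ode} with $l=1$, $\widehat f=0$ and $y(0)=(G(0),0)$. As in Step 2, it has order $0$ with weight $G$. By \eqref{diag}, the ratio $\varpi=y_-/y_+$ satisfies $\varpi'=-2\lambda\varpi+O(1/L)(1+\varpi^2)$. As $\lambda$ is bounded below, $\varpi=O(1/L)$ for large $j$. Then $y_+'=(g+O(1/L))y_+$, so $y_+\asymp G$.

By \eqref{gauss}, $G^2$ is concentrated where $|\xi-L/2|\lesssim\sqrt L$, and there $s=\pm s_*+O(L^{-1/2})$. Hence, for $\mathfrak c=(c,\pm)$,
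\[
\mathsf H_{\mathfrak c}:=\tfrac12\bigl\langle\psi^2\,\widehat w_{\mathfrak c,r}(\widehat w_{\mathfrak c,\theta},\widehat w_{\mathfrak c,z})\bigr\rangle
=\mathsf h_{\mathfrak c}\bigl(c_*\sqrt{1+s_*^2}\,N\mp s_*K+O(L^{-1/2})\bigr),\qquad\mathsf h_{\mathfrak c}\asymp L^{-1/2}.
\]
For large $j$, the two vectors $\mathsf H_{(c,\pm)}$ form a basis at each point of the cell. Let $Y_{\mathfrak c}[\Sigma]$ denote the coordinates of $\Sigma$ in this basis. The linear maps $Y_{\mathfrak c}$ and their derivatives are bounded by powers of $j$. By \eqref{margin} and the uniform continuity of $e$, we have $Y_{\mathfrak c}[T]\asymp\sqrt L\,|T|\gtrsim\e\zeta$ on the cell for large $j$. We fix $q_*$ so that all these requirements on $j$ are met; they do not depend on $\alpha$ or $l$.

It follows that $Y_{\mathfrak c}[T]^{\pm1/2}$ has order $\pm\frac12$ with weight $\zeta^{\pm1/2}$. Define $w_0$ and $w$ as in \eqref{curl}, with respective principal parts
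\[
\sum_{\mathfrak c}\chi_c\sqrt{Y_{\mathfrak c}[T]}\;\psi\widehat w_{\mathfrak c}\cos\varphi_{\mathfrak c}\qquad\hbox{and}\qquad
\sum_{\mathfrak c}\chi_c\frac{Y_{\mathfrak c}[\Sigma]}{2\sqrt{Y_{\mathfrak c}[T]}}\;\psi\widehat w_{\mathfrak c}\cos\varphi_{\mathfrak c}.
\]
The scalar coefficients are independent of $\xi$, so \eqref{symbol} gives the bounds on $\cL$. Since distinct labels have disjoint supports and $\sum\chi_c^2=1$, the principal parts give exactly $T$ and $\Sigma$ in the expressions for $\cC$. The remainders in \eqref{curl} gain $\frac12-\kappa$.
\end{proof}

\subsection{The correction of the mean flow}
We call \emph{state} a pair
\[
u=u_B+w_0+w+m,\qquad p=p_B+\pi_0+\pi+\pi_m,
\]
where $(w,\pi)$ is a pulse of order $1-2\kappa$, $m$ is a mean flow of order $1-\kappa$, and $\pi_m\in\cM^0$. Its residual splits as
\[
\NS_\mu(u,p)=\cR_w+\overline\cR+\cN,
\]
where $\overline\cR$ is the angular mean and $\cR_w$ is a wave. Write $\overline\cR_{\tan}=(\overline\cR_\theta,\overline\cR_z)$, and define the fluxes $\mathsf J=(\mathsf J_\theta,\mathsf J_z)$ by
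\[
\mathsf J_\theta=\int_0^\infty r^2\bigl(\av{\overline{u_\theta u_z}}-u_\theta^0u_z^0\bigr)dr,\qquad
\mathsf J_z=\int_0^\infty r\bigl(\av{\overline{u_z^2+p}}-(u^0_z)^2-p^0\bigr)dr .
\]
With $\mathsf u=\av{\overline u}$, the conservative form of the equations reads
\begin{equation}\label{cons}
\av{\overline\cR_{\tan}}=(\p_t-\mu\p_z^2)(\mathsf u_\theta,\mathsf u_z)+\dive_r\bigl(\cC(u,u)-(r\p_r(\mathsf u_\theta/r),\p_r\mathsf u_z)\bigr)+\p_z\av{\overline{(u_\theta u_z,\,u_z^2+p)}} .
\end{equation}
Subtract the same identity for $(u^0,p^0)$, and integrate the two components against $r^2$ and $r$. The residual of $(u^0,p^0)$ contributes nothing, because $T$ has compact support in $X$ and by Theorem \ref{profile}(3). The corresponding integrals of $\mathsf u-u^0$ vanish by construction. Hence
\begin{equation}\label{mom}
\int_0^\infty r^2\av{\overline\cR_\theta}\,dr=\p_z\mathsf J_\theta,\qquad\int_0^\infty r\av{\overline\cR_z}\,dr=\p_z\mathsf J_z .
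\end{equation}

\begin{lemma}\label{mean}
{\sl Suppose that a state has $\overline\cR\in\cM^\alpha$ and $\mathsf J\in\cS^\alpha$, with $\alpha\ge1-\kappa$. One can add a mean flow of order $\alpha$ and a pressure in $\cM^\alpha$ so that $\cR_w$ changes by an element of $\cW^\alpha$, the new fluxes belong to $\cS^{\alpha+\frac12}$, and the new mean residual is the old $\av{\overline\cR_{\tan}}$ plus an element of $\cM^{\alpha+\frac12}$.}
\end{lemma}

\begin{proof}
For a mean flow $m'$ of order $\alpha$ and $\pi'\in\cM^\alpha$, counting orders gives
\begin{equation}\label{linmean}
\cL(m',\pi')=\p_\tau(m'_\theta e_\theta+m'_ze_z)+(\tp_r\pi'-2\Omega m'_\theta)e_r+\cM^{\alpha+1-2\kappa}.
\end{equation}
We take $(m',\pi')$ as the sum of an oscillating part and a slow part.

Let $\widetilde\cR=\overline\cR-\av{\overline\cR}$. On functions with zero $\tau$-average, the primitive $\p_\tau^{-1}$ with zero average costs only a factor $\ell^2$. So $\mathsf K=\varrho^{-1}\p_\tau^{-1}$ raises the order by $\kappa$. The operator $\mathsf K_*=\sum_{i=0}^9(-\mathsf K\p_r)^i\mathsf K$ satisfies
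\[
\tp_r\mathsf K_*g=g+\p_r(-\mathsf K\p_r)^9\mathsf Kg,
\]
and the last term gains one order. Put
\[
m^o_\theta=-\p_\tau^{-1}\widetilde\cR_\theta,\qquad\psi^o=-\mathsf K_*(r\p_\tau^{-1}\widetilde\cR_z),\qquad\pi^o=\mathsf K_*(2\Omega m_\theta^o-\widetilde\cR_r).
\]
These have zero $\tau$-average, and by \eqref{linmean} they cancel $\widetilde\cR$ modulo $\cM^{\alpha+1-2\kappa}$.

Next choose $m^s_\theta$ and $m_z^s$, independent of $\tau$ and supported in $X\in\mathcal I$, such that
\begin{gather*}
\int r\,m_z^s\,dr=0,\qquad\int r^3\Omega\,m^s_z\,dr=-\mathsf J_\theta,\qquad\int r^2m^s_\theta\,dr=0,\\
\int2\Omega\,m_\theta^s\,dr=\int\av{\overline\cR_r}\,dr,\qquad\int r^2\Omega\,m^s_\theta\,dr=\mathsf J_z+\frac12\int r^2\av{\overline\cR_r}\,dr .
\end{gather*}
To do so, take a fixed cutoff times a linear combination of the relevant weights. The Gram matrices are invertible by Theorem \ref{profile}(4), so $m_\theta^s,m_z^s\in\cM^\alpha$. By \eqref{prim}, the functions
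\[
\psi^s=\int_0^rr\,m_z^s\,dr,\qquad\pi^s=\int_0^r\bigl(2\Omega m_\theta^s-\av{\overline\cR_r}\bigr)dr
\]
belong to $\cM^\alpha$. The slow part cancels $\av{\overline\cR_r}$, and an integration by parts gives $\int r\pi^s\,dr=-\mathsf J_z$. Since $u_B=u^0$ and $u_z^0=0$ on $\mathcal I$, the linear change of $\mathsf J$ is exactly $-\mathsf J$.

The remaining changes of $\overline\cR$ and $\mathsf J$ come from products of mean flows, and have order at least $\alpha+1-\kappa$. By \eqref{alg}, the interaction of $m'$ with $w_0+w$ belongs to $\cW^\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We say that a state has \emph{level} $\beta$ if
\[
\cR_w\in\cW^{\beta-\frac12},\qquad\overline\cR\in\cM^\beta,\qquad\mathsf J\in\cS^\beta .
\]

\step1{The initial state.} Start from $(u_B+w_0,p_B+\pi_0)$. By Lemmas \ref{back} and \ref{pulse}(2), \eqref{alg} and \eqref{cons},
\[
\cR_w\in\cW^{1-\kappa},\qquad\overline\cR\in\cM^{1-\kappa},\qquad\av{\overline\cR_{\tan}}\in\cM^{\frac32-\kappa},\qquad\mathsf J\in\cS^1 .
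\]
Lemma \ref{mean} with $\alpha=1-\kappa$ produces a state of level $\beta_0=\frac32-\kappa$.

\step2{Raising the level.} Consider a state of level $\beta\ge\beta_0$. First add the pulse of order $\beta-\frac12$ given by Lemma \ref{pulse}(1) for $f=-\cR_w$. Its interactions with $w_0+w$, with $m$ and with itself have order at least $\beta-\kappa$, by \eqref{alg}. So now
\[
\cR_w\in\cW^{\beta-\kappa},\qquad\overline\cR\in\cM^{\beta-\kappa},\qquad\mathsf J\in\cS^\beta .
\]
The two integrals in \eqref{mom} belong to $\cS^{\beta+1}$. Subtracting fixed bumps with these integrals and using \eqref{prim}, we can write
\[
\av{\overline\cR_{\tan}}=-\dive_r\Sigma+\cM^{\beta+1},\qquad\Sigma\in\cM^{\beta-\kappa}.
\]
Add the pulse of order $\beta-\frac12-\kappa$ given by Lemma \ref{pulse}(3) for this $\Sigma$. In \eqref{cons}, its product with $w_0$ cancels $-\dive_r\Sigma$ up to order $\beta+\frac12-2\kappa$. Its products with the other pulses and with itself have order at least $\beta+\frac12-3\kappa$, and the terms with $\p_z$ have higher order. Together with \eqref{alg}, this gives
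\[
\cR_w\in\cW^{\beta-2\kappa},\qquad\overline\cR\in\cM^{\beta-2\kappa},\qquad\av{\overline\cR_{\tan}}\in\cM^{\beta+\frac12-3\kappa},\qquad\mathsf J\in\cS^{\beta-\kappa}.
\]
Lemma \ref{mean} with $\alpha=\beta-2\kappa$ now yields level $\beta+\frac12-3\kappa=\beta+\frac15$. The added pulses have order at least $1-2\kappa$ and the added mean flow has order at least $1-\kappa$, so the result is again a state.

We thus obtain states $(u_n,p_n)$ of level $\beta_n=\beta_0+n/5$, all defined on $\{q<q_*\}$. The increment from $n$ to $n+1$ is given by a vector potential, an axisymmetric swirl and a pressure. Each has order at least $\beta_n-1$ and is supported in the closed annulus.

\step3{Summation.} Substitute \eqref{tau} and return to physical units. Each space-time derivative costs at most a factor $q^{-2}$, and $\ell^C\sqrt\zeta\lesssim|\log q|^C$. So every potential, velocity, pressure or residual $g$ in $\cM^\alpha$ or $\cW^\alpha$ extends smoothly by zero across the edges, and
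\[
|\p_{t,x}^Ig|\le C_{I,g}\,q^{\gamma\alpha-2|I|-4}.
\]
Multiply the potential, the swirl and the pressure of the $n$-th increment by $\chi_0(q/\delta_n)$, where $\chi_0$ is a cutoff equal to $1$ near $0$. Choose $\delta_n\downarrow0$ so fast that these products satisfy
\[
|\p^I_{t,x}g|\le2^{-n}q^{\gamma(\beta_n-2)-2|I|-4}\qquad\hbox{for }|I|\le n .
\]
Add the corresponding velocities and pressures to $(u_0,p_0)$. The sum $(u,p)$ is locally finite for $q>0$, and $\dive u=0$.

Fix $I$. For large $n$ and small $q$, comparison with $(u_n,p_n)$ gives
\[
|\p^I_{t,x}\NS_\mu(u,p)|\le C_{I,n}\,q^{\gamma\beta_n-C_I},
\]
with $C_I$ independent of $n$. So every derivative of $\NS_\mu(u,p)$ is $O(q^N)$ for every $N$.

Outside the annulus, $(u,p)$ is the exact core or the exact exterior swirl, and the residual vanishes. Inside it, $r\asymp q^{1/2}$. By Theorem \ref{profile}(3), $(u,p)$ is therefore smooth on a neighborhood of the origin in $\{t\le0\}\times\R^3$, except at the origin itself. The residual extends smoothly to the origin. The same comparison with $u_n$ shows that $|u|\lesssim q^{-A}\le|t|^{-A}$.

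\step4{Localization.} By construction $u=\curl\mathsf A+u^\flat e_\theta$, where $u^\flat$ is axisymmetric and $\mathsf A$ vanishes for $X\ge X_b$. Both terms are smooth away from the origin of space-time. Let $\chi(t,r,z)$ be a smooth cutoff, equal to $1$ near this origin, with small support contained in $\{t>-T_*,\ |x|<\frac12\}$. Put
\[
v=\curl(\chi\mathsf A)+\chi u^\flat e_\theta,\qquad f=\NS_\mu(v,\chi p).
\]
Then $\dive v=0$, $v$ vanishes near $t=-T_*$, and $f$ is smooth and compactly supported on $\{t\le0\}\times\R^3$. Seeley's extension operator \cite{Seeley} extends $f$ to a smooth compactly supported function of all times.

To make the force horizontal, add to the velocity, the pressure and the force their mirror images in the plane $\{x_3=-1\}$. The supports are disjoint, so \eqref{ANS} still holds. Now $f^3$ is odd about this plane, so $\phi=\int_{-\infty}^{x_3}f^3\,dx_3$ is smooth and compactly supported. Subtract $\na\phi$ from the force and $\phi$ from the pressure. Finally, translate time by $T_*$.

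\step5{The blow-up.} Property (1) follows from the energy identity. On $\{z=0\}$ we have $\eta=0$ and $q=T_*-t$. For $X\le X_a$ and $t$ near $T_*$, the velocity is that of the exact core. Hence $v^3(t,0)=c_0q^{-A}$, and
\[
v_\theta=q^{-A}\sqrt{2X}\bigl(F+O(q^{2\gamma})\bigr)
\]
on a disc of radius comparable to $q^{1/2}$. With the upper bound of Step 3, this proves \eqref{rate}. It also gives
\[
\|v(t)\|_{\cB^{0,\frac12}}\gtrsim\|v(t,\cdot,0)\|_{L^2(\R^2)}\gtrsim q^{\frac12-A}=(T_*-t)^{-\gamma}.
\]
All bounds are uniform for $0\le\mu\le1$, so the same $q_*$, $\delta_n$ and $\chi$ serve for all such $\mu$. This completes the proof of Theorem \ref{main}. \qed

\appendix
\section{Tool box on analytic solutions and loops}

Write an axisymmetric field as $(u_r,u_\theta,u_z)=(rV,r\Omega,u)$, and let $s=r^2/2$. With $\mathsf D=\p_t+2sV\p_s+u\p_z-\mathsf e\mu\p_z^2$, consider the system
\begin{equation}\label{core}
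\begin{aligned}
2\p_s(sV)&=-\p_zu,&2(s\p_s^2+2\p_s)\Omega&=(\mathsf D+2V)\Omega,\\
2(s\p_s^2+\p_s)u&=\mathsf Du+\p_zp,\qquad&\p_sp&=\Omega^2-\mathsf e\,(\mathsf DV+V^2+\p_s\p_zu).
\end{aligned}
\end{equation}
For $\mathsf e=1$ this is exactly \eqref{ANS} with $f=0$.

\begin{lemma}\label{CK}
{\sl Let $\mathcal O'\Subset\mathcal O$ be bounded open sets of $\mathbb C^2_{t,z}$, and let $\mathsf e\in\mathbb C$ satisfy $(1+\mu)|\mathsf e|\le1$.
\begin{itemize}
\item[(1)] Prescribe $(\Omega,u,p)|_{s=0}$, holomorphic on $\mathcal O$ and bounded by $C_0$. The unique formal power series solution of \eqref{core} in $s$ converges on $\mathcal O'\times\{|s|\le s_0\}$. The radius $s_0$ and the bounds depend only on $C_0,\mathcal O,\mathcal O'$. The solution is holomorphic in $\mathsf e$, and inherits continuous or holomorphic dependence of the data on parameters.
\item[(2)] Let $\mathsf e=0$, fix $(V,u)$ as in {\rm(1)}, and let $g,\phi$ be holomorphic on $\mathcal O$. Let $\Omega$ solve the linear second equation of \eqref{core} with $\Omega|_{s=0}=ge^{\Lambda\phi}$. Then, with $\mathcal J$ as in \eqref{bessel},
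\[
e^{-\Lambda\phi}\,\Omega|_{s=Y/\Lambda}\longrightarrow g\,\mathcal J\bigl(-Y\,\mathsf D\phi|_{s=0}\bigr)\qquad\hbox{as }\Lambda\to\infty,
\]
locally uniformly for $(t,z,Y)\in\mathcal O'\times\mathbb C$.
\end{itemize}}
\end{lemma}

\begin{proof}
We use the Nagumo norms $\|g\|_n=\sup_{\mathcal O}\min(1,\operatorname{dist}(\cdot,\p\mathcal O))^n|g|$. They decrease in $n$ and satisfy
\[
\|gg'\|_{n+n'}\le\|g\|_n\|g'\|_{n'},\qquad\|\p g\|_{n+1}\le C(n+1)\|g\|_n,
\]
the second by Cauchy's inequality. Denote the coefficients of $s^k$ by a subscript $k$, and put
\[
x_k=\|\Omega_k\|_{2k}+\|u_k\|_{2k}+\frac{\|p_k\|_{2k+1}}{k+1},\qquad y_k=x_k+\sum_{i=0}^kx_ix_{k-i}.
\]
The first equation gives $V_k=-\p_zu_k/(2k+2)$, so $\|V_k\|_{2k+1}\le Cx_k$. In the next two equations, the coefficient of $s^k$ on the left is $2(k+1)(k+2)\Omega_{k+1}$, respectively $2(k+1)^2u_{k+1}$. On the right it is bounded by $C(k+1)^2y_k$ in $\|\cdot\|_{2k+2}$. The last equation then gives $(k+1)\|p_{k+1}\|_{2k+3}\le C(k+1)^2y_k$.

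Thus $x_{k+1}\le Cy_k$. So $\sum x_ks^k$ is majorized by the analytic solution of $x=x_0+Cs(x+x^2)$. This proves (1); the dependence on parameters follows from uniform convergence.

For (2), the function $G=e^{-\Lambda\phi}\Omega$ solves $2(s\p_s^2+2\p_s)G=(\mathsf D+2V+\Lambda\mathsf D\phi)G$. Work on a set between $\mathcal O'$ and $\mathcal O$, where $|u_i|+|V_i|\le C^{i+1}$. For $\Lambda\ge1$, the numbers $g_k=\Lambda^{-k}\|G_k\|_k$ satisfy
\[
g_{k+1}\le\frac C{k+1}\sum_{i=0}^k(C/\Lambda)^ig_{k-i}.
\]
For every $\vartheta>0$, induction gives $g_k\le C_\vartheta\vartheta^k$, uniformly for $\Lambda\ge2C/\vartheta$. Each $G_k$ is a polynomial in $\Lambda$ whose coefficient of $\Lambda^k$ is the top one and equals $g\,(\mathsf D\phi|_{s=0}/2)^k/(k!(k+1)!)$. Dominated convergence proves (2).
\end{proof}

The last tool is the fundamental lemma of Gromov's convex integration. The following form is the proposition on loop families in \cite[Section 3.1]{DMN}, applied on a slightly larger open rectangle.

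\begin{lemma}\label{loops}
{\sl Let $E\subset\R^2$ be a compact rectangle, $E_0\subset E$ a compact set, and $\cA\subset E\times\R^2$ a relatively open set with fibers $\cA_x$. Let $\beta,g:E\to\R^2$ be smooth, with $\beta=g$ near $E_0$. Suppose that for each $x$, $\beta(x)\in\cA_x$, and $g(x)$ lies in the convex hull of the connected component of $\cA_x$ containing $\beta(x)$. Then there is a smooth map $\widetilde g:E\times\R/\Z\to\R^2$ such that $\widetilde g(x,\vartheta)\in\cA_x$, $\int_0^1\widetilde g(x,\vartheta)\,d\vartheta=g(x)$, and $\widetilde g(x,\vartheta)=g(x)$ for $x$ near $E_0$.}
\end{lemma}

\end{document}
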